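\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Fh}{\widehat F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{On the finitely generated subgroups of free profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The closed subgroups of free profinite groups are the projective profinite groups, but much less is known about their abstract subgroups. By a theorem of Bridson, Conder and Reid, the fundamental group of a closed hyperbolic $3$-manifold is never dense in a free profinite group. We show that such a group can nevertheless be a subgroup. In fact every closed hyperbolic $3$-manifold has a finite cover whose group lies in the free profinite group of rank two, because the latter contains all right-angled Artin groups. In the opposite direction we give a cohomological condition which every subgroup satisfies. The two results together decide which closed aspherical $3$-manifold groups, and which K\"ahler groups, have a subgroup of finite index inside a free profinite group.
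\vskip 0.3cm
\noindent MSC: 20E18, 20F36, 57K30, 32Q15
\end{abstract}

\section{Introduction}

Let $\Fh_r$ be the profinite completion of the free group $F_r$ of rank $r$. We are concerned with the finitely generated groups which occur in $\Fh_r$ as abstract subgroups. One source of interest in them is Remeslennikov's problem on profinite rigidity: a finitely generated residually finite group with the same finite quotients as $F_r$ is a dense subgroup of $\Fh_r$.

\begin{definition}{\rm
A group $\Gamma$ \emph{embeds} in a group $P$ if there is an injective homomorphism $\Gamma\to P$. If $P$ is profinite, the image is not required to be closed or dense. We say that $\Gamma$ \emph{virtually embeds} in $P$ if a subgroup of finite index in $\Gamma$ embeds in $P$.}
\end{definition}

The rank plays no role here: a finitely generated group which embeds in some free profinite group embeds in $\Fh_2$, see Lemma \ref{ranktwo}.

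E. Breuillard, T. Gelander, J. Souto and P. Storm \cite{BGSS} showed that $\Fh_2$ contains surface groups, and J. Barlev and T. Gelander \cite{BG} treated limit groups. It is folklore that direct products of free groups also occur, since a product of free pro-$p$ groups over distinct primes $p$ is projective.

An obstruction was found by M. Bridson, M. Conder and A. Reid \cite{BCR}: the first $\ell^2$-Betti number of a finitely presented dense subgroup of $\Fh_r$ is at least $r-1$. This number vanishes for closed hyperbolic $3$-manifolds, so their groups are not dense in any $\Fh_r$. The same estimate holds in free pro-$p$ groups \cite{BR}. There it excludes all embeddings of these groups, because closed subgroups of free pro-$p$ groups are free. For recent work on groups with free profinite completion, and on the discrete homology of free pro-$p$ groups, see the preprints \cite{P1} and \cite{P2}; we do not use their results.

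A closed subgroup of $\Fh_r$ need not be free, so the argument of \cite{BCR} leaves a question open: can the group of a closed hyperbolic $3$-manifold embed in a free profinite group? We have not seen in the literature any hyperbolic subgroup of $\Fh_2$ of cohomological dimension greater than two. In this paper we answer the question affirmatively and produce hyperbolic subgroups of every dimension.

\section{Statements of the main results}

Our first theorem gives the complete answer, up to finite covers, for closed aspherical $3$-manifolds.

\begin{theorem}\label{three}
Let $M$ be a closed orientable aspherical $3$-manifold. The group $\pi_1(M)$ virtually embeds in $\Fh_2$ if and only if $M$ admits a Riemannian metric of non-positive sectional curvature. In particular, every closed hyperbolic $3$-manifold has a finite cover whose fundamental group embeds in $\Fh_2$.
\end{theorem}

The word ``virtually'' cannot be deleted from the first assertion; a flat example is given in \S\ref{soluble}.

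The embeddings come from the next result. For a finite simplicial graph $\Lambda$ with vertex set $V$, the right-angled Artin group $A_\Lambda$ has generators $x_v$, $v\in V$, and a relation $x_ux_v=x_vx_u$ for each edge $uv$.

\begin{theorem}\label{raag}
Suppose that the vertices of a finite graph $\Lambda$ are labelled by primes so that adjacent vertices have different labels, and let $\pi$ be the set of labels. Then $A_\Lambda$ embeds in a projective pro-$\pi$ group. Consequently, every right-angled Artin group embeds in $\Fh_2$.
\end{theorem}

Finitely generated special groups in the sense of F. Haglund and D. Wise embed in right-angled Artin groups \cite{HW}. Hence $\Fh_2$ virtually contains every cubulated hyperbolic group \cite{Agol} and every finitely generated Coxeter group \cite{HW2}. By \cite{BHW} it contains the fundamental group of a closed hyperbolic $n$-manifold for every $n\ge 2$. The proof of Theorem \ref{raag} is short. Its point is to use several primes; as recalled above, one prime does not suffice for a closed hyperbolic $3$-manifold.

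For the converse implications we need a condition on subgroups which are not dense.

\begin{theorem}\label{obstruction}
Let $\Gamma$ be a subgroup of a projective profinite group and let $1\ne g\in\Gamma$. Then there are a normal subgroup $\Gamma'\subset\Gamma$ of finite index, a prime $p$ and a subspace
$$W\subset H^1(\Gamma';\Q_p)=\Hom(\Gamma',\Q_p)$$
with the following properties:
\begin{enumerate}
\item $W$ is invariant under conjugation by $\Gamma$;
\item $a\cup b=0$ in $H^2(\Gamma';\Q_p)$ for all $a,b\in W$;
\item some $a\in W$ is nonzero on $\langle g\rangle\cap\Gamma'$.
\end{enumerate}
\end{theorem}

A \emph{K\"ahler group} is the fundamental group of a compact K\"ahler manifold. For these groups Theorem \ref{obstruction} turns out to be a complete obstruction.

\begin{theorem}\label{kahler}
A K\"ahler group virtually embeds in $\Fh_2$ if and only if it virtually embeds in a direct product of finitely many closed orientable surface groups and a finitely generated free abelian group.
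\end{theorem}

P. Py \cite{Py} obtained this restriction for K\"ahler subgroups of Coxeter groups and right-angled Artin groups. In view of Theorem \ref{raag}, Theorem \ref{kahler} extends his result.

We do not classify all finitely generated subgroups of $\Fh_2$. For the groups in Theorems \ref{three} and \ref{kahler}, virtual embedding in $\Fh_2$ is equivalent to virtual embedding in a right-angled Artin group. This equivalence fails for finitely generated groups in general, see \S\ref{soluble}. The following also remains undecided.
\vskip 0.3cm
{\bf Question}: Does the group of every closed hyperbolic $3$-manifold embed in $\Fh_2$, without passing to a finite cover?
\vskip 0.3cm
After preparations in \S\S\ref{proj}--\ref{isotropic} and the examples of \S\ref{soluble}, the four theorems are proved in \S\ref{proofs}. In \S\ref{appl} we apply them to lattices in simple Lie groups.

\section{Projective profinite groups}\label{proj}

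Homomorphisms between profinite groups are understood to be continuous. We write $\Z_p$ for the $p$-adic integers. A profinite group $P$ is \emph{projective} if, for every epimorphism $E\to Q$ of profinite groups, each homomorphism $P\to Q$ lifts to $E$. We use three standard facts, see \cite[\S\S7.6, 7.7]{RZ} and \cite[Chapter I]{Serre}.
\begin{enumerate}
\item[(P1)] Free profinite groups are projective, and so are closed subgroups of projective groups.
\item[(P2)] A profinite group is projective if and only if, for each prime $p$, its Sylow $p$-subgroups are free pro-$p$ groups.
\item[(P3)] A pro-$p$ group $\Phi$ is free if and only if its continuous cohomology group $H^2(\Phi;\F_p)$ vanishes.
\end{enumerate}

\begin{lemma}\label{ranktwo}
A finitely generated group which embeds in a projective profinite group embeds in $\Fh_2$.
\end{lemma}

\begin{proof}
The closure $P$ of the image is projective by (P1), and it is a quotient of $\Fh_n$ for some $n\ge2$. By projectivity the epimorphism $\Fh_n\to P$ splits, so $P$ is isomorphic to a closed subgroup of $\Fh_n$. Finally, $F_n$ is a subgroup of finite index in $F_2$, and therefore $\Fh_n$ is an open subgroup of $\Fh_2$.
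\end{proof}

\section{Adjoining a new prime}\label{newprime}

Semidirect products of groups of coprime orders are a classical source of projective groups. We need a version which keeps track of abstract subgroups and of endomorphisms.

Let $Q$ be a profinite group, let $D_1,\dots,D_m$ be closed subgroups and let $p$ be a prime. For an open normal subgroup $U\subset Q$ let $\Phi_U$ be the free pro-$p$ group on the finite set
$$\Omega_U=\bigsqcup_{j=1}^m Q/UD_j .$$
The finite group $Q/U$ permutes $\Omega_U$ and hence acts on $\Phi_U$. The profinite groups $P_U=\Phi_U\rtimes Q/U$ form an inverse system. Put
\begin{equation}\label{P}
P=\varprojlim_U P_U=\Phi\rtimes Q,\qquad \Phi=\varprojlim_U\Phi_U .
\end{equation}
Let $e_j\in\Phi$ be the element whose image in $\Phi_U$ is the basis element $UD_j\in Q/UD_j$. It commutes with $D_j$.

\begin{proposition}\label{step}
The group \eqref{P} has the following properties.
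\begin{enumerate}
\item If $Q$ is projective and its order is prime to $p$, then $P$ is projective.
\item Let $H\subset Q$ be an abstract subgroup, put $B_j=H\cap D_j$, and let $F$ be the abstract free group on the $H$-set $\bigsqcup_j H/B_j$. Then the homomorphism $F\rtimes H\to P$ which is the inclusion on $H$ and sends the basis element $hB_j$ to $he_jh^{-1}$ is injective.
\item Let $\theta$ be an endomorphism of $Q$ with $\theta(D_j)\subset D_j$ for all $j$, and let $J\subset\{1,\dots,m\}$. Then $\theta$ extends to an endomorphism of $P$ which fixes $e_j$ for $j\in J$ and sends $e_j$ to $1$ for $j\notin J$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The Sylow $p$-subgroup of $P$ is $\Phi$. We have
$$H^2(\Phi;\F_p)=\varinjlim_U H^2(\Phi_U;\F_p)=0,$$
so $\Phi$ is free by (P3). For $q\ne p$, a Sylow $q$-subgroup of $Q$ is a Sylow $q$-subgroup of $P$. Now apply (P2).

(2) It is enough to show that $F\to\Phi$ is injective. The map $H/B_j\to Q/D_j$ is injective, and $D_j=\bigcap_U UD_j$. Thus the finitely many basis elements occurring in a given reduced word $w\ne1$ have distinct images in $\Omega_U$ when $U$ is small. The image of $w$ is then a nontrivial element of the abstract free group on $\Omega_U$. Free groups are residually $p$, so this image is nontrivial in $\Phi_U$.

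(3) Given $U$, the subgroup $U'=\theta^{-1}(U)$ is open and normal. Define $P_{U'}\to P_U$ on $Q/U'$ by means of $\theta$, and on the basis of $\Phi_{U'}$ by
$$qU'D_j\ \longmapsto\ \begin{cases}\theta(q)UD_j,& j\in J,\\ 1,& j\notin J.\end{cases}$$
This is well defined because $\theta(U'D_j)\subset UD_j$. It respects the actions, so it is a homomorphism. The composites $P\to P_{U'}\to P_U$ are compatible as $U$ varies, and their limit is the required endomorphism.
\end{proof}

\section{Characters of open subgroups}\label{isotropic}

In this section $P$ is a projective profinite group. By (P1) its open subgroups are projective as well.

\begin{lemma}\label{detect}
For every $1\ne g\in P$ there are an open normal subgroup $U\subset P$, a prime $p$ and a homomorphism $a:U\to\Z_p$ which is nonzero on every positive power of $g$ lying in $U$.
\end{lemma}

\begin{proof}
Let $C$ be the closure of $\langle g\rangle$. For some prime $p$ there is an epimorphism $C\to\Z/p$; it is nonzero on $g$. Choose an open normal subgroup $U$ of $P$ such that $C\cap U$ lies in its kernel. We obtain a homomorphism
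$$CU\to CU/U=C/(C\cap U)\to\Z/p .$$
Since $CU$ is open in $P$, this lifts to $a:CU\to\Z_p$, and $a(g)\ne0$. Then $a(g^n)=na(g)\ne0$ for all $n>0$. Restrict $a$ to $U$.
\end{proof}

In particular $P$ is torsion-free.

\begin{lemma}\label{cup}
Let $U\subset P$ be an open subgroup and let $a,b:U\to\Q_p$ be continuous homomorphisms. Then the cocycle $(x,y)\mapsto a(x)b(y)$ is a coboundary.
\end{lemma}

\begin{proof}
The images of $a$ and $b$ are compact, so after rescaling we may assume that they lie in $\Z_p$. The group of upper unitriangular $3\times3$ matrices over $\Z_p$ maps onto $\Z_p^2$ by its two superdiagonal entries. Lift $(a,b):U\to\Z_p^2$ along this epimorphism. The corner entry $c$ of the lift satisfies $c(xy)=c(x)+c(y)+a(x)b(y)$.
\end{proof}

For a finitely generated subgroup of $P$, Lemma \ref{detect} implies that cyclic subgroups are virtual retracts. A. Minasyan \cite{Min} showed that this property always extends to finitely generated abelian subgroups. We give the argument in the form in which it is needed.

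\begin{corollary}\label{abelian}
Let $\Gamma\subset P$ be a subgroup and let $Z\subset\Gamma$ be a finitely generated abelian subgroup. For all sufficiently small open normal subgroups $U\subset P$, the map $(Z\cap U)\otimes\Q\to H_1(\Gamma\cap U;\Q)$ is injective.
\end{corollary}

\begin{proof}
Identify $(Z\cap U)\otimes\Q$ with $Z\otimes\Q$, and let $K_U\subset Z\otimes\Q$ be the kernel of the map. If $U'\subset U$ then $K_{U'}\subset K_U$. Choose $U$ for which $\dim K_U$ is least. If $K_U\ne0$, it contains $g\otimes1$ for some $1\ne g\in Z$. Lemma \ref{detect} provides $U'$ with $g\otimes1\notin K_{U'}$, and then $K_{U\cap U'}$ is smaller than $K_U$. Hence $K_U=0$, and the same holds for all smaller $U$.
\end{proof}

\section{The case of a soluble group}\label{soluble}

Two soluble examples show the limits of the statements in \S2.

\begin{proposition}\label{solb}
A nontrivial soluble subgroup of a projective profinite group has infinite abelianisation.
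\end{proposition}

\begin{proof}
Its closure is a nontrivial soluble projective group. It therefore maps onto $\Z/p$ for some $p$, and this map lifts to $\Z_p$. The lift is nonzero on the given dense subgroup.
\end{proof}

The Hantzsche--Wendt manifold is a closed orientable flat $3$-manifold whose fundamental group is soluble and has finite abelianisation. By Proposition \ref{solb} this group does not embed in $\Fh_2$. It does embed virtually, since it contains $\Z^3$ with finite index.

\begin{proposition}
The wreath product $\Z\wr\Z$ embeds in $\Fh_2$, but it does not virtually embed in a right-angled Artin group.
\end{proposition}

\begin{proof}
Choose distinct primes $p_i\equiv1 \pmod{2^i}$, $i\ge1$, and roots of unity $\zeta_i\in\Z_{p_i}$ of order $2^i$. Form $P=\big(\prod_i\Z_{p_i}\big)\rtimes\Z_2$, where $1\in\Z_2$ acts by multiplication by $(\zeta_i)$. By (P2) the group $P$ is projective. A nonzero $f\in\Z[t^{\pm1}]$ cannot vanish at roots of unity of infinitely many different orders. Hence $f\mapsto(f(\zeta_i))_i$ gives an embedding of $\Z\wr\Z=\Z[t^{\pm1}]\rtimes\Z$ in $P$, and Lemma \ref{ranktwo} applies.

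Every subgroup of finite index in $\Z\wr\Z$ is soluble and nonabelian. On the other hand, two non-commuting elements of a right-angled Artin group generate a free group \cite{Bau}.
\end{proof}

\section{Proofs of Theorems \ref{three}, \ref{raag}, \ref{obstruction} and \ref{kahler}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{raag}]
For $S\subset V$ let $A_S\subset A_\Lambda$ be generated by the $x_v$ with $v\in S$. Let $\rho_S$ be the endomorphism of $A_\Lambda$ which fixes these generators and kills the others; it is a retraction onto $A_S$. We prove the following by induction on $|\pi|$:
\begin{quote}
$A_\Lambda$ embeds in a projective pro-$\pi$ group to which every $\rho_S$ extends as a continuous endomorphism.
\end{quote}
The case of the empty graph is trivial. The inductive step follows the poly-free filtration of S. Hermiller and Z. \v Suni\'c \cite{HS}.

Choose $p\in\pi$. Let $V_p$ be the set of vertices labelled $p$, and put $V'=V\setminus V_p$ and $H=A_{V'}$. The group $H$ is the right-angled Artin group of the subgraph spanned by $V'$. By induction it lies in a projective pro-$(\pi\setminus\{p\})$ group $Q$ to which its retractions extend.

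No two vertices of $V_p$ are adjacent, so the set $\lk v$ of neighbours of $v\in V_p$ is contained in $V'$. Put $B_v=A_{\lk v}$. Then
$$A_\Lambda=\big\langle H,\ x_v\ (v\in V_p)\ \big|\ [x_v,B_v]=1\big\rangle\ \cong\ F\rtimes H,$$
where $F$ is free on $\bigsqcup_{v\in V_p}H/B_v$ and the basis element $hB_v$ corresponds to $hx_vh^{-1}$.

Let $D_v$ be the closure of $B_v$ in $Q$. The extension of $\rho_{\lk v}$ to $Q$ fixes $B_v$ pointwise, and hence also $D_v$. An element $h\in H\cap D_v$ therefore satisfies $h=\rho_{\lk v}(h)\in B_v$. This shows that
$$H\cap D_v=B_v .$$
Form the group $P$ of \eqref{P} from $Q$, the subgroups $D_v$ and the prime $p$. By parts (1) and (2) of Proposition \ref{step}, $P$ is a projective pro-$\pi$ group and $A_\Lambda$ embeds in $P$, with $x_v\mapsto e_v$ for $v\in V_p$.

Let $S\subset V$, and let $\theta$ be the extension of $\rho_{S\cap V'}$ to $Q$. We have $\theta(B_v)\subset B_v$, so $\theta(D_v)\subset D_v$. Part (3) of Proposition \ref{step}, with $J=S\cap V_p$, gives an endomorphism of $P$ which agrees with $\rho_S$ on all generators. The induction is complete.

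Any finite graph can be labelled with pairwise distinct primes, so the last assertion follows from Lemma \ref{ranktwo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Take $U$ and $p$ as in Lemma \ref{detect} and put $\Gamma'=\Gamma\cap U$. Let $W$ consist of the restrictions to $\Gamma'$ of all continuous homomorphisms $U\to\Q_p$. Property (1) holds because $U$ is normal, (2) follows from Lemma \ref{cup}, and (3) from Lemma \ref{detect}.
\end{proof}

For Theorem \ref{three} we use the following result, which combines work of I. Agol, Y. Liu, P. Przytycki and D. Wise; see \cite[Corollary 1.4]{PW}.
\begin{enumerate}
\item[(S)] A closed orientable aspherical $3$-manifold has virtually special fundamental group if and only if it admits a metric of non-positive curvature.
\end{enumerate}
We also need a gluing construction in the manner of B. Leeb \cite{Leeb}; compare \cite{Liu}.

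\begin{lemma}\label{metric}
Let $N$ be a closed $3$-manifold obtained by gluing, along their boundary tori, finitely many products $\Sigma\times S^1$, where each $\Sigma$ is a compact orientable surface with nonempty boundary and $\chi(\Sigma)<0$. Suppose that $H_1(T;\R)\to H_1(N;\R)$ is injective for each gluing torus $T$. Then $N$ admits a metric of non-positive curvature.
\end{lemma}

\begin{proof}
Fix a Euclidean inner product on $H_1(N;\R)$. Its restriction to $H_1(T;\R)$ determines a flat metric on each gluing torus $T$, up to isotopy.

Consider a piece $\Sigma\times\R/\Z$, with circle coordinate $t$. Let $f\in H_1(N;\R)$ be the class of the circle factor, and let $d_1,\dots,d_k$ be the classes of the boundary curves of $\Sigma\times\{0\}$. By hypothesis $f$ and $d_i$ are linearly independent. Thus the component of $d_i$ orthogonal to $f$ has length $\ell_i>0$.

Give $\Sigma$ a metric $g_\Sigma$ of non-positive curvature which is a flat product near the boundary and has boundary lengths $\ell_i$. One obtains it from a hyperbolic metric with slightly shorter geodesic boundary by flattening the collars, as in \cite{Leeb}. Let $\alpha$ be a closed $1$-form on $\Sigma$ with periods $\gamma\mapsto\langle\gamma,f\rangle/|f|$, chosen on each collar to be a constant multiple of the angular form. Put on the piece the metric
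$$g_\Sigma+\big(|f|\,dt+\alpha\big)^2 .$$
As $\alpha$ is closed, this is locally the product of $g_\Sigma$ with a line. It has non-positive curvature, and near the boundary it is the product of a flat torus with an interval. On the $i$-th boundary torus a closed geodesic in the class $nd_i+mf$ has squared length
$$n^2\ell_i^2+\Big(m|f|+n\frac{\langle d_i,f\rangle}{|f|}\Big)^2=|nd_i+mf|^2 .$$
So both sides of each gluing torus induce the flat metric fixed at the start. The gluing maps are therefore isotopic to isometries, and the metrics on the pieces fit together.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
If $M$ has a metric of non-positive curvature, then by (S) and \cite{HW} the group $\pi_1(M)$ virtually embeds in a right-angled Artin group. Theorem \ref{raag} shows that it virtually embeds in $\Fh_2$.

We turn to the converse. By (S) it suffices to find a metric of non-positive curvature on some finite cover of $M$. We may therefore replace $M$ by finite covers, and assume that $\Gamma=\pi_1(M)\subset\Fh_2$. We go through the cases given by geometrisation, see \cite{AFW}. If $M$ is Euclidean, hyperbolic or modelled on $\mathbf H^2\times\R$, there is nothing to prove. If the geometric decomposition of $M$ has a hyperbolic piece, the metric exists by \cite{Leeb}.

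Suppose that $M$ is modelled on $\mathrm{Nil}$ or $\widetilde{\mathrm{SL}}_2$. After a finite cover, $M$ is a circle bundle with nonzero Euler number over a closed orientable surface of positive genus. Every finite cover of $M$ is again such a bundle, so its fibre is rationally null-homologous. This contradicts Corollary \ref{abelian} for the fibre subgroup $Z\cong\Z$.

Suppose that $M$ is modelled on $\mathrm{Sol}$. After a finite cover, $M$ is a torus bundle with Anosov monodromy, and every finite cover of $M$ has first Betti number one. This contradicts Corollary \ref{abelian} for the fibre subgroup $Z\cong\Z^2$.

There remains the case of a graph manifold with nontrivial geometric decomposition. After a finite cover all pieces are products as in Lemma \ref{metric}, see \cite{KL}, and this remains true in further finite covers. Apply Corollary \ref{abelian} to the fundamental groups $Z_T$ of the finitely many gluing tori $T$. We get a normal subgroup $\Gamma'\subset\Gamma$ of finite index such that each $(Z_T\cap\Gamma')\otimes\Q$ injects into $H_1(\Gamma';\Q)$. Let $N$ be the corresponding cover. The group of each gluing torus of $N$ is conjugate in $\Gamma$ to some $Z_T\cap\Gamma'$, and conjugation acts on $H_1(\Gamma';\Q)$ by automorphisms. Hence Lemma \ref{metric} applies to $N$.
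\end{proof}

For Theorem \ref{kahler} we introduce a term. A \emph{Fuchsian kernel} of a group $\Delta$ is a finitely generated normal subgroup $R$ such that $\Delta/R$ is isomorphic to a cocompact lattice in $\mathrm{PSL}_2(\R)$. If $\Delta=\pi_1(X)$ with $X$ compact K\"ahler, these are exactly the kernels defined by holomorphic fibrations of $X$ over closed hyperbolic $2$-orbifolds, see \cite{Cat2}, \cite{PyBook}. We use three known facts about a K\"ahler group $\Delta$.
\begin{enumerate}
\item[(K1)] $\Delta$ has only finitely many Fuchsian kernels \cite{Del}.
\item[(K2)] If the cup product vanishes on a subspace $W\subset H^1(\Delta;\C)$ of dimension at least two, then $\Delta$ has a Fuchsian kernel on which all elements of $W$ vanish. This is F. Catanese's isotropic subspace theorem \cite{Cat1}.
\item[(K3)] All but finitely many of the characters $\chi:\Delta\to\C^*$ with $H^1(\Delta;\C_\chi)\ne0$ are trivial on some Fuchsian kernel of $\Delta$. This is part of the description of the Green--Lazarsfeld set due to Beauville, Simpson, Campana and Delzant, see \cite{Del}.
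\end{enumerate}
Recall also that a finitely generated normal subgroup of a cocompact Fuchsian group is trivial or has finite index.

\begin{proof}[Proof of Theorem \ref{kahler}]
Closed orientable surface groups embed in right-angled Artin groups \cite{CW}, and a finite direct product of right-angled Artin groups is again one. So the condition is sufficient, by Theorem \ref{raag}.

Subgroups of finite index in K\"ahler groups are K\"ahler. For necessity we may thus consider a K\"ahler group $\Gamma\subset\Fh_2$. Let $\Delta$ be the intersection of all subgroups of index at most two in $\Gamma$. Let $R_1,\dots,R_s$ be the Fuchsian kernels of $\Delta$, where $s=0$ is allowed.

Let $\mathcal E$ be the set of characters $\chi$ of $\Delta$ of finite order for which one of the following holds:
\begin{enumerate}
\item[(a)] $H^1(\Delta;\C_\chi)\ne0$, and $\chi$ is not trivial on any $R_i$;
\item[(b)] for some $i$ there is a nonzero homomorphism $u:R_i\to\C$ with $u(\gamma r\gamma^{-1})=\chi(\gamma)u(r)$ for all $\gamma\in\Delta$ and $r\in R_i$.
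\end{enumerate}
The set $\mathcal E$ is finite, by (K3) and because each $\Hom(R_i,\C)$ has finite dimension. Choose a subgroup $\Delta_1\subset\Delta$ of finite index on which all $\chi\in\mathcal E$ are trivial, and whose image in each $\Delta/R_i$ is torsion-free. These images are closed orientable surface groups. It is therefore enough to prove that the homomorphism
\begin{equation}\label{product}
\Delta_1\ \longrightarrow\ H_1(\Delta_1;\Q)\times\prod_{i=1}^s\Delta/R_i
\end{equation}
is injective.

Suppose that $g\ne1$ lies in its kernel, and apply Theorem \ref{obstruction} to $g\in\Gamma$. Properties (1)--(3) survive restriction to a smaller normal subgroup of finite index in $\Gamma$, so we may assume that $\Gamma'\subset\Delta_1$. Fix an embedding of fields $\Q_p\subset\C$, and replace $W$ by its complex span in $H^1(\Gamma';\C)$; the three properties still hold. Choose $a\in W$ and a power $h\in\Gamma'$ of $g$ with $a(h)\ne0$. The element $h$ also lies in the kernel of \eqref{product}.

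\emph{Case 1: $\dim W\ge2$.} By (K2), $W$ vanishes on a Fuchsian kernel $S$ of $\Gamma'$. We first check that $S$ is normal in $\Gamma$. For $\gamma\in\Gamma$, the subgroup $\gamma S\gamma^{-1}$ is finitely generated and normal in $\Gamma'$, and $W$ vanishes on it by invariance. Its image in $\Gamma'/S$ is trivial or has finite index. In the second case $W$ would vanish on a subgroup of finite index in $\Gamma'$, which is impossible. Thus $\gamma S\gamma^{-1}\subset S$.

The group $\Gamma/S$ contains a cocompact Fuchsian group with finite index. By Nielsen realisation \cite{Ker} it acts properly and cocompactly by isometries on the hyperbolic plane. The kernel $S^+\subset\Gamma$ of this action contains $S$ with finite index, so it is finitely generated. The subgroup $\Delta$ preserves orientation. Hence $S^+\cap\Delta$ is a Fuchsian kernel of $\Delta$, that is, one of the $R_i$. It follows that $h\in S^+$, so a positive power of $h$ lies in $S$. Then $a(h)=0$, a contradiction.

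\emph{Case 2: $\dim W=1$.} There is a character $\chi$ of $\Delta$, trivial on $\Gamma'$, with $a(\gamma x\gamma^{-1})=\chi(\gamma)a(x)$ for $\gamma\in\Delta$ and $x\in\Gamma'$. This says that $a$ is a $\Delta$-invariant element of $H^1(\Gamma';\C_\chi)$. Since $\Delta/\Gamma'$ is finite, $a$ is the restriction of a cocycle
$$c:\Delta\to\C,\qquad c(xy)=c(x)+\chi(x)c(y).$$
In particular $H^1(\Delta;\C_\chi)\ne0$.

If $\chi\in\mathcal E$, then $c$ restricts to a homomorphism on $\Delta_1$. As $h$ is trivial in $H_1(\Delta_1;\Q)$, we get $c(h)=0$. If $\chi\notin\mathcal E$, then (a) fails, so $\chi$ is trivial on some $R_i$. The restriction of $c$ to $R_i$ is then a homomorphism, and the cocycle identity gives $c(\gamma r\gamma^{-1})=\chi(\gamma)c(r)$ for $r\in R_i$. Since (b) fails, this restriction is zero. As $h\in R_i$, again $c(h)=0$. Either way this contradicts $c(h)=a(h)\ne0$.

We conclude that \eqref{product} is injective.
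\end{proof}

\section{An application}\label{appl}

The preceding results determine the simple Lie groups which have a cocompact lattice inside a free profinite group.

\begin{theorem}\label{lattice}
Let $G$ be a connected noncompact simple Lie group with trivial centre. Some cocompact lattice of $G$ embeds in $\Fh_2$ if and only if $G$ is locally isomorphic to $\mathrm{SO}(n,1)$ for some $n\ge2$.
\end{theorem}

\begin{proof}
For every $n\ge2$ the standard cocompact arithmetic lattices of $\mathrm{SO}(n,1)$ are virtually special \cite{BHW}. By Theorem \ref{raag} they have subgroups of finite index which embed in $\Fh_2$.

Conversely, let $\Gamma\subset G$ be a cocompact lattice which embeds in $\Fh_2$. It is torsion-free, and by Theorem \ref{obstruction} a subgroup of finite index has infinite abelianisation. So $G$ does not have property (T). By the theorems of Kazhdan and Kostant \cite{BHV}, $G$ is locally isomorphic to $\mathrm{SO}(n,1)$ or to $\mathrm{SU}(n,1)$. The group $\mathrm{SU}(1,1)$ is locally isomorphic to $\mathrm{SO}(2,1)$, so we must exclude $\mathrm{SU}(n,1)$ with $n\ge2$.

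In that case $\Gamma$ is a hyperbolic K\"ahler group of cohomological dimension $2n\ge4$. By Theorem \ref{kahler}, a subgroup $\Gamma_1$ of finite index embeds in a finite product of surface groups and a free abelian group. In a torsion-free non-elementary hyperbolic group, any two nontrivial normal subgroups intersect nontrivially. Hence one of the projections is injective on $\Gamma_1$. Then $\Gamma_1$ is abelian or has cohomological dimension at most two, and both are absurd.
\end{proof}

Finally, by M. Jarden's free generators theorem \cite[\S18.5]{FJ}, almost every pair of elements of $\mathrm{Gal}(\overline\Q/\Q)$ generates a closed subgroup isomorphic to $\Fh_2$. Thus this Galois group contains all right-angled Artin groups, and fundamental groups of closed hyperbolic manifolds of every dimension $n\ge2$.

\end{document}
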